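\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Ss}{\mathcal S}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ae}{\mathcal A^{\mathrm{eff}}_\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\para}[2]{\section*{\S #1. #2}\setcounter{section}{#1}%
\setcounter{equation}{0}\setcounter{theorem}{0}}

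\begin{document}

\title[Homogenization up to the Rayleigh time]{Homogenization of nonstationary equations
with random coefficients \\ up to the Rayleigh time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In $L_2(\R^d)$, $d\ge1$, we consider the operator $\A_\eps=-\div g(x/\eps)\nabla$, where $g$
is a bounded and uniformly positive definite random matrix generated by independent
variables. Neither smoothness nor small contrast is assumed. The operators
$e^{-\A_\eps t}$, $\Re t\ge0$, and $e^{-it\A_\eps^{1/2}}$, $t\in\R$, are approximated by the
same functions of a deterministic differential operator with constant coefficients. In the
norm of operators from a Sobolev space to the mean square space, the error is
$O(\eps+\eps^{d/2-\kappa}(1+|t|)^{1/2})$ for every $\kappa>0$. Hence homogenization of waves
persists almost up to the Rayleigh scattering time $\eps^{-d}$, whereas two-scale expansions
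reach the time $\eps^{-d/2}$. A lower bound shows that the exponents in the estimate for
waves are sharp. We also approximate the resolvent in the operator norm for individual
realizations, and prove that eigenfunctions with a small eigenvalue $\lambda$ are spread over
distances at least $\lambda^{-(d+1)/2+\kappa}$.
\end{abstract}

\maketitle

\section*{Introduction}

This work belongs to the quantitative theory of homogenization, and more precisely to the
study of operator error estimates. General background can be found in the books
\cite{ZhKO} and \cite{AKM}.

\subsection*{0.1. The class of operators.}
We study the acoustics operator $\A_\eps=-\div g(x/\eps)\nabla$ in $L_2(\R^d)$. The real
symmetric matrix $g(x)$ is measurable, bounded and uniformly positive definite. It is random:
independent identically distributed variables are attached to the points of $\Z^d$, and
$g(x)$ is determined by the variables near $x$. Random checkerboards, Poisson inclusions of
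bounded size, periodic media, and periodic media with independent defects all belong to this
class. The expectation is denoted by $\E$, and $\mathfrak H$ is the space of random functions
$u$ with $\E\|u\|^2_{L_2(\R^d)}<\infty$.

\textit{The problem} is to find how long the evolution generated by $\A_\eps$ can be described
by a deterministic homogeneous medium, when this evolution has no dissipation.

\subsection*{0.2. Operator error estimates. Survey.}
For periodic coefficients, Birman and Suslina \cite{BSu1} derived sharp estimates in operator
norms from the Floquet--Bloch theory near the bottom of the spectrum. Meshkova and Suslina
\cite{MSu} considered periodic systems in a bounded domain and proved that
\begin{equation}\label{0.1}
\|e^{-\A_\eps t}-e^{-\A^0t}\|_{L_2\to L_2}\le C\eps(t+\eps^2)^{-1/2}e^{-ct},\quad t\ge0,
\end{equation}
where $\A^0$ is the classical effective operator. They integrate a two-parametric estimate of
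the resolvent along a contour. Two circumstances are essential there: the coefficients are
periodic, and the contour stays far from the spectrum.

Either restriction can be removed if the other one is kept. For periodic media, Schr\"odinger
type and hyperbolic equations were studied in \cite{BSu2,DoSu} in $\R^d$, and hyperbolic
equations in a bounded domain in \cite{M,LiS}. For random media there are sharp results on
elliptic and parabolic equations; see \cite{GO,AKM} and the recent paper \cite{GeX}.

Much less is known if both restrictions are dropped. Physically, a wave of unit length loses
the fraction $\eps^d$ of its energy per unit time by scattering on the inhomogeneities. This is
Rayleigh's law (see \cite{Sh}). So one expects an error of order $(\eps^d|t|)^{1/2}$ and a time
horizon $\eps^{-d}$. The best rigorous results known to us are due to Benoit and Gloria
\cite{BeG} and to Duerinckx, Gloria and Ruf \cite{DuGR}. They use two-scale expansions. Since
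stationary correctors exist only in orders below $d/2$, the error is at best of order
$\eps^{d/2}|t|$, and the horizon is $\eps^{-d/2}$. In this way Duerinckx and Gloria \cite{DuG}
showed that eigenfunctions with a small eigenvalue $\lambda$ have width at least
$\lambda^{-\beta}$, with an exponent $\beta\le(d+2)/4$. For $d=1$, Sch\"affner and Schweizer
\cite{SS} found the horizon $\eps^{-1}$ in the special case of matched impedance. The
scattering time has also been reached for \textit{weak} disorder, where there is a small
coupling constant; see, e.~g., \cite{SSW,LuS,BDH}.

\subsection*{0.3. Main results.}
We reach the Rayleigh time, up to an arbitrarily small loss in the exponent, in every dimension
and for every contrast. There is a deterministic even polynomial
$P(\xi)=g^0\xi\cdot\xi+O(|\xi|^4)$, where $g^0$ is the classical effective matrix, such that the
operator $\Ae=\eps^{-2}P(\eps D)$ satisfies
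\begin{align}
\label{0.2}
\|e^{-it\A_\eps^{1/2}}-e^{-it(\Ae)^{1/2}}\|_{H^{(d+1)/2}\to\mathfrak H}
&\le C\bigl(\eps+\eps^{d/2-\kappa}(1+|t|)^{1/2}\bigr),\quad t\in\R,\\
\label{0.3}
\|e^{-\A_\eps t}-e^{-\Ae t}\|_{H^{d/2+1}\to\mathfrak H}
&\le C\bigl(\eps+\eps^{d/2-\kappa}(1+|t|)^{1/2}\bigr),\quad \Re t\ge0,
\end{align}
for every $\kappa>0$ (Theorem 5.1). Estimate \eqref{0.3} includes imaginary $t$, that is, the
Schr\"odinger type equation. For $d\le2$ we have $\Ae=\A^0$. Thus, in the plane, the
classical homogenized wave equation is valid for $|t|\le\eps^{-2+\kappa}$, almost as long as
in a periodic medium.

Estimate \eqref{0.2} is sharp. For every two-phase random checkerboard, every $s\ge0$, small
$\eps$, and $\eps^{-\kappa}\le T\le\eps^{-d}$, any family of deterministic operators $K(t)$
satisfies (Theorem 7.1)
\begin{equation}\label{0.4}
\sup_{0\le t\le T}\|\cos(t\A_\eps^{1/2})-K(t)\|_{H^s\to\mathfrak H}\ge\eps^{d/2+\kappa}T^{1/2}.
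\end{equation}

For an individual realization there is in general no norm convergence in $L_2(\R^d)$, because
somewhere in $\R^d$ the medium is atypical on a large set. In balls of polynomial size, however,
we approximate the resolvent of $\A=\A_1$ in the operator norm, at a small energy $\lambda$
and at distances down to $\lambda^{(d+2)/2-\kappa}$ from the spectrum (Theorem 6.1). It follows
that eigenfunctions are spread over the length $\lambda^{-(d+1)/2+\kappa}$ (Theorem 6.2), which
is almost the mean free path.

We treat only scalar equations in the whole space. We do not remove the loss $\kappa$, and we do
not describe the scattered wave at times of order $\eps^{-d}$ or longer.

\subsection*{0.4. Method.}
No correctors are constructed. Let $R=(\A-z)^{-1}$, where $z=\tau^2+i\eta$ and $\tau$ is small.
The central quantity is the norm $\Theta=\|\1_B\nabla R\|^2$, where $B$ is a ball of fixed size.
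It measures how strongly one cell radiates. We prove that $\Theta$ is essentially at most
$1+\tau^d/\eta$, as in a homogeneous medium, for $\eta\ge\tau^{d+2-\kappa}$. We lower $\eta$ in
finitely many steps, each of which has three parts.
\begin{enumerate}
\item By the Efron--Stein inequality, the relative fluctuations of $R$ are of order
$\tau\Theta^{1/2}$.
\item The mean of $R$ has a symbol $(\sigma(\xi,z)-z)^{-1}$. If the fluctuations are small, then
$\sigma$ almost satisfies Euler's equation $\xi\cdot\partial_\xi\sigma=2\sigma$. This bounds the
measure of the resonant set of $\xi$, although $\sigma$ itself is not yet known.
\item Large-scale Lipschitz regularity transfers the resulting bound from the scale of the
wavelength to one cell. This improves the estimate for $\Theta$.
\end{enumerate}
The polynomial $P$ is extracted from $\sigma$ only afterw-ards.

Several ingredients are borrowed. The use of variance inequalities in homogenization follows
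Gloria and Otto \cite{GO}. Large-scale regularity is due to Armstrong and Smart \cite{AS}. The
induction in $\eta$ and the notation $\prec$ come from local laws for random matrices
\cite{ErY}. Scalar and matrix concentration inequalities for the resolvent were applied to the
weakly disordered Anderson model by Black, Drogin and Hern\'andez \cite{BDH}. The regularity of
the averaged symbol for $z=0$ is the subject of \cite{Bo,Du}. Part (2) is what allows us to do
without a small coupling constant.

\subsection*{0.5. Plan of the paper.}
There are two chapters. Chapter 1 (\S\S1--4) studies the resolvent near the spectrum. We define
$\sigma$ in \S1, collect known tools in \S2, estimate $\Theta$ in \S3, and construct the effective
operator in \S4. Chapter 2 (\S\S5--7) contains the main results: the exponentials are treated in
\S5, individual realizations in \S6, and sharpness in \S7.

\subsection*{0.6. Notation.}
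The symbol $\|\cdot\|$ without an index means the norm in $L_2(\R^d)$ or the corresponding
operator norm. For a random element $X$ of a normed space we put $[X]_p=(\E\|X\|^p)^{1/p}$; so
$[\,\cdot\,]_2$ is the norm of $\mathfrak H$. The Fourier transform $\widehat f$ is unitary,
$D=-i\nabla$, and $\nabla^*=-\div$. We write $B(x,r)$ for a ball, $\1_E$ for multiplication by the
indicator of $E$, and $Q=[-\frac12,\frac12)^d$, $Q_y=y+Q$, $\R_+=[0,\infty)$. The letters $C$
and $c$ denote positive constants that may change from line to line.

\section*{Chapter 1. The resolvent near the spectrum}

\para{1}{The class of operators. The direct integral}

\subsection*{1.1. The class of operators.}
Let $\omega=(\omega_y)_{y\in\Z^d}$ be independent identically distributed random variables, and
let $(T_y\omega)_{y'}=\omega_{y+y'}$. A measurable function $v(x,\omega)$ is called
\textit{stationary} if $v(x+y,\omega)=v(x,T_y\omega)$ for $y\in\Z^d$. The following condition is
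assumed throughout.

\begin{condition}
The real symmetric $(d\times d)$-matrix $g(x,\omega)$ is stationary, satisfies
$\alpha\le g\le\alpha^{-1}$ with some $\alpha>0$, and depends only on those $\omega_y$ for which
$|x-y|<r_0$. Here $r_0\ge\sqrt d$ is fixed.
\end{condition}

We call $d,\alpha,r_0$ the \textit{initial data}. Constants depend only on them and on the
auxiliary parameters $\kappa,\gamma,p,N,M$ introduced below. We put $B_y=B(y,r_0)$.

Let $\A$ be the selfadjoint operator in $L_2(\R^d)$ generated by the form $(g\nabla u,\nabla u)$
on $H^1(\R^d)$. By dilation, $\A_\eps$ is unitarily equivalent to $\eps^{-2}\A$. The classical
theorem of Kozlov and Papanicolaou--Varadhan (see \cite{ZhKO}) says that almost surely the
resolvent of $\A_\eps$ converges strongly to that of $\A^0=-\div g^0\nabla$. The
\textit{effective matrix} $g^0\ge\alpha$ is constant and deterministic.

\subsection*{1.2. The direct integral.}
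Let $\Hs$ be the Hilbert space of stationary functions with the inner product
$(u,v)_\Hs=\E\int_Qu\overline v\,dx$, and let $\Hs^1=\{v\in\Hs:\nabla v\in\Hs^d\}$. Put
$\nabla_\xi=\nabla+i\xi$. The closed form
$$
a_\xi[u,v]=(g\nabla_\xi u,\nabla_\xi v)_\Hs,\quad u,v\in\Hs^1,
$$
generates an operator $\A(\xi)\ge0$ in $\Hs$. Let $\widetilde Q=[-\pi,\pi)^d$. By stationarity
and the Parseval identity for Fourier series, the map
$$
(v_\xi)\mapsto(2\pi)^{-d/2}\int_{\widetilde Q}e^{i\xi\cdot x}v_\xi(x,\omega)\,d\xi
$$
is unitary from $L_2(\widetilde Q;\Hs)$ onto $\mathfrak H$. It commutes with $\E$ and with
multiplication by $g$, and it takes $\nabla_\xi$ to $\nabla$. So $\A$ is the direct integral of
the operators $\A(\xi)$. A deterministic function $f$ with
$\operatorname{supp}\widehat f\subset\widetilde Q$ corresponds to $v_\xi=\widehat f(\xi)\cdot1$.
Let $\rho_\xi$ be the spectral measure of $\A(\xi)$ associated with the vector $1$. For such $f$
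and for bounded Borel functions $F$ and $G$ we get
\begin{equation}\label{1.1}
[F(\A)f-G(D)f]_2^2=\int|\widehat f(\xi)|^2\int|F(\lambda)-G(\xi)|^2\,d\rho_\xi(\lambda)\,d\xi.
\end{equation}

\subsection*{1.3. The function $\sigma(\xi,z)$.}
Let $\Hs_\perp$ be the orthogonal complement of $1$ in $\Hs$, and let $\A_\perp\ge0$ be the operator
in $\Hs_\perp$ generated by the restriction of $a_\xi$. Since
$|a_\xi[1,v]|\le C|\xi|a_\xi[v,v]^{1/2}$, there is $b\in\Hs_\perp$ with $\|b\|_\Hs\le C|\xi|$ such
that $a_\xi[1,v]=(b,\A_\perp^{1/2}v)_\Hs$ on $\Hs^1\cap\Hs_\perp$. For $z\notin\R_+$ we put
$$
\phi_\perp=-\A_\perp^{1/2}(\A_\perp-z)^{-1}b,\quad\phi=\phi(\xi,z)=1+\phi_\perp,\quad
\sigma(\xi,z)=a_\xi[\phi,1].
$$
Checking $v=1$ and $v\in\Hs_\perp$ separately, we see that
\begin{equation}\label{1.2}
a_\xi[\phi,v]-z(\phi,v)_\Hs=(\sigma-z)(1,v)_\Hs,\quad v\in\Hs^1.
\end{equation}
Hence
\begin{equation}\label{1.3}
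(\A(\xi)-z)^{-1}1=m\phi,\qquad m(\xi,z):=\frac1{\sigma(\xi,z)-z}=\int\frac{d\rho_\xi(\lambda)}{\lambda-z}.
\end{equation}
Let $\nu_\xi$ be the spectral measure of $\A_\perp$ associated with $b$, multiplied by $\lambda$.
It has no atom at zero, and
\begin{equation}\label{1.4}
\sigma=a_\xi[1,1]-\int\frac{d\nu_\xi(\lambda)}{\lambda-z},\quad
\|\phi_\perp\|_\Hs^2=\int\frac{d\nu_\xi(\lambda)}{|\lambda-z|^2},\quad
\int\frac{d\nu_\xi(\lambda)}\lambda\le C|\xi|^2.
\end{equation}
In particular,
\begin{equation}\label{1.5}
|\Im(\sigma-z)|\ge|\Im z|,\qquad|\sigma|\le C|\xi|^2|z|/|\Im z|.
\end{equation}
Complex conjugation in $\Hs$ shows that $\sigma$ is even in $\xi$. Clearly, $\sigma(0,z)=0$.

\begin{lemma}
Let $q=a_\xi[\phi,\phi]$. Then $q=\sigma+z\|\phi_\perp\|_\Hs^2$, and
\begin{gather}
\label{1.6}
\alpha|\xi|^2\le\alpha\|\nabla_\xi\phi\|_\Hs^2\le q\le C|\xi|^2+2|z|\,\|\phi_\perp\|_\Hs^2,\\
\label{1.7}
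|\xi\cdot\partial_\xi\sigma-2\sigma|\le C|\xi|\bigl(|\xi|+|z|^{1/2}\|\phi_\perp\|_\Hs\bigr)\|\phi_\perp\|_\Hs.
\end{gather}
\end{lemma}

\begin{proof}
The formula for $q$ is \eqref{1.2} with $v=\phi$. Together with $|\sigma|\le C|\xi|q^{1/2}$, it
gives the upper bound in \eqref{1.6}. The lower bound holds because the mean value of
$\nabla_\xi\phi$ is $i\xi$.

Let $\widetilde\phi=\phi(\xi,\overline z)$. By \eqref{1.2},
$\sigma=a_\xi[\phi,\widetilde\phi]-z(\phi_\perp,\widetilde\phi_\perp)_\Hs$, and the first variation
of this expression with respect to $\phi_\perp$ and $\widetilde\phi_\perp$ vanishes. Therefore
$$
\xi\cdot\partial_\xi\sigma=(g\,i\xi\phi,\nabla_\xi\widetilde\phi)_\Hs+(g\nabla_\xi\phi,i\xi\widetilde\phi)_\Hs.
$$
Replace $\phi$ by $1$ in the first term, and $\widetilde\phi$ by $1$ in the second. As
$\nabla_\xi1=i\xi$, the result is $a_\xi[1,\widetilde\phi]+a_\xi[\phi,1]=2\sigma$. The error is
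estimated by \eqref{1.6}, since $\|\widetilde\phi_\perp\|_\Hs=\|\phi_\perp\|_\Hs$.
\end{proof}

\para{2}{Preliminaries}

Unless stated otherwise, from now on $R=R(z)=(\A-z)^{-1}$ and
\begin{equation}\label{2.1}
z=\tau^2+i\eta,\quad0<\tau\le1,\quad\tau^{d+2}\le\eta\le\tau^2.
\end{equation}
Let $X\ge0$ be a random variable and $Y>0$ a number, both depending on $\tau$ and possibly on other
parameters. We write $X\prec Y$ if $[X]_p\le C_{p,\kappa}\tau^{-\kappa}Y$ for all $p<\infty$ and
$\kappa>0$, uniformly in the parameters. In this case the probability that $X>\tau^{-\kappa}Y$
is $O(\tau^N)$ for all $\kappa>0$ and $N$. The relation $\prec$ is preserved under products and
under maxima of $O(\tau^{-N})$ variables. All upper bounds of this kind below are trivial if
$\tau$ is separated from zero, so we may always assume that $\tau$ is small.

\subsection*{2.1. Deterministic estimates.}
The spectral theorem and the energy identity give
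\begin{equation}\label{2.2}
\|R\|\le\eta^{-1},\quad\|\nabla R\|\le C\tau\eta^{-1},\quad
\|\nabla Rf\|\le C(\tau\|Rf\|+\tau^{-1}\|f\|).
\end{equation}
We also use the Combes--Thomas estimate
\begin{equation}\label{2.3}
\|\1_{B_y}R\1_{Q_x}\|+\|\1_{B_y}\nabla R\1_{Q_x}\|\le C\tau^{-d-2}\exp(-c\tau^{d+1}|x-y|).
\end{equation}
Indeed, $\|(\A+\tau^2)R\|\le C\tau^2/\eta$. Conjugation by $e^{\psi}$ with
$|\nabla\psi|\le c\eta/\tau$ changes the form of $\A$ by at most $Cc\eta/\tau^2$ times the form of
$\A+\tau^2$. So the Neumann series converges if $c$ is small. These estimates hold for every
$\omega$, and also with $\overline z$ in place of $z$.

\subsection*{2.2. Large-scale regularity.}
Let $\operatorname{av}(u,r)^2$ be the mean value of $|\nabla u|^2$ over $B(0,r)$. The next theorem
is the only result of quantitative homogenization that we need. For $d=1$ it is obvious.

\begin{theorem}[{\cite{AS}, \cite[Theorem 3.3]{AKM}}]
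There is a random variable $\mathcal X\ge r_0$, with $[\mathcal X]_p\le C_p$ for all $p<\infty$, such
that $\operatorname{av}(u,r)\le C\operatorname{av}(u,r')$ whenever $\mathcal X\le r\le r'$ and
$\div g\nabla u=0$ in $B(0,r')$.
\end{theorem}

We put $w_\ell(x)=(1+|x|/\ell)^{-d}$ and $\Y=C\mathcal X^{d/2}$, where $C$ is large enough.

\begin{lemma}
$1^\circ$. If $\ell\ge2r_0$, $u\in H^1(B(0,\ell))$, and $\div g\nabla u$ is bounded, then
\begin{equation}\label{2.4}
\|\nabla u\|_{L_2(B_0)}\le\Y\bigl(\ell^{-1-d/2}\|u\|_{L_2(B(0,\ell))}+\ell\|\div g\nabla u\|_{L_\infty(B(0,\ell))}\bigr).
\end{equation}
$2^\circ$. For $\ell\ge1$ and $f\in L_2(\R^d)$ we have
\begin{equation}\label{2.5}
\|\nabla e^{-\ell^2\A}f\|_{L_2(B_0)}\le C\Y\ell^{-1-d/2}\|w_\ell f\|.
\end{equation}
\end{lemma}

\begin{proof}
If $\ell\le2\mathcal X$, then \eqref{2.4} follows from the Caccioppoli inequality. Otherwise let
$\ell_j=2^{-j}\ell$, $1\le j\le J$, where $\mathcal X\le\ell_J<2\mathcal X$. Let $u_j$ solve
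$\div g\nabla u_j=0$ in $B(0,\ell_j)$ with the boundary values of $u$. Then
$\operatorname{av}(u-u_j,\ell_j)\le C\ell_j\|\div g\nabla u\|_{L_\infty}$. Applying Theorem 2.1 to $u_1$
and to the differences $u_{j+1}-u_j$, we obtain
$$
\operatorname{av}(u,\ell_J)\le C\operatorname{av}(u,\ell/2)+C\ell\|\div g\nabla u\|_{L_\infty}.
$$
Now the Caccioppoli inequality gives \eqref{2.4}.

The kernels of $e^{-t\A}$ and $t\A e^{-t\A}$ are bounded by $Ct^{-d/2}e^{-c|x-y|^2/t}$
(see \cite[Chapter 3]{Da}). So the function $u=e^{-\ell^2\A}f$ satisfies
$|u|+\ell^2|\A u|\le C\ell^{-d/2}\|w_\ell f\|$ in $B(0,2r_0\ell)$, and \eqref{2.5} follows from
\eqref{2.4}.
\end{proof}

\subsection*{2.3. Concentration inequalities.}
Let $\omega'$ be an independent copy of $\omega$. The superscript $(y)$ means that $\omega_y$ is
replaced by $\omega_y'$.

\begin{proposition}
Let $X(\omega)$ be bounded, and let $\Delta_y=X-X^{(y)}$.

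\noindent$1^\circ$. If $X$ takes values in a Hilbert space and $2\le p<\infty$, then
$$
[X-\E X]_p\le C_p\Bigl[\Bigl(\sum_y\|\Delta_y\|^2\Bigr)^{1/2}\Bigr]_p.
$$
$2^\circ$. If $X$ is an $(n\times n)$-matrix and $p\ge1$ is an integer, then, with the operator norm,
$$
[X-\E X]_{2p}\le C_p\,n^{1/2p}\Bigl(\Bigl[\sum_y\Delta_y^*\Delta_y\Bigr]_p+\Bigl[\sum_y\Delta_y\Delta_y^*\Bigr]_p\Bigr)^{1/2}.
$$
\end{proposition}

These are known versions of the Efron--Stein inequality. Assertion $1^\circ$ follows from the
inequalities of Burkholder and Stein \cite{Pi}, because the martingale differences of $X$ are
conditional expectations of the $\Delta_y$. Assertion $2^\circ$ is \cite[Theorem 4.2]{PMT}, applied
to the Hermitian dilation of $X$. One passes from finitely many variables to countably many by
taking conditional expectations.

\para{3}{The local estimate for the resolvent}

We put
$$
\Theta_y(z)=\|\1_{B_y}\nabla R(z)\|^2,\quad\Theta=\Theta_0,\quad\theta(z)=1+\tau^d/\eta.
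$$
The variables $\Theta_y$ and $\Theta_y^{(y)}$ have the same law as $\Theta$. Since $R(\overline z)$ is
$R(z)$ times a unitary operator, we also have $\Theta_y=\|R\nabla^*\1_{B_y}\|^2$. The aim of this
section is the following theorem.

\begin{theorem}
Let $0<\kappa<1$ and $\tau^{d+2-\kappa}\le\eta\le\tau^2$. Then $\Theta(z)\prec\theta(z)$. Moreover, for
$|\xi|\le1$,
\begin{equation}\label{3.1}
\|\phi_\perp(\xi,z)\|_\Hs^2\prec\theta(z)(|\xi|^2+\tau^2),\qquad q\le C(|\xi|^2+\tau^2).
\end{equation}
\end{theorem}

\subsection*{3.1. Passage from the wavelength to one cell.}
Fix a real even function $\chi\in C_0^\infty(B(0,1))$ with $\chi(0)=1$. Let $S=\chi(D/M_1\tau)$, where
$M_1\ge1$ is chosen in the next lemma. We write $(Su)(x)=(u,f_x)$. The functions $\widehat f_x$ are
bounded by a constant and supported in $|\xi|\le M_1\tau$. Thus $\|f_x\|^2\le C\tau^d$.

\begin{lemma}
There is a number $M_1$, depending only on the initial data, such that the estimate
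\begin{equation}\label{3.2}
\|R(z)f_x\|^2\prec\tau^{d-2}/\eta,\quad\text{uniformly in }x\in\R^d,
\end{equation}
implies $\Theta(z)\prec\theta(z)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the spectral projection of $\A$ for $[0,4\tau^2]$, and let $\Pi_\mu$ be the one for
$(\mu^2/4,\mu^2]$, where $\mu=2^j\tau\le1$, $j\ge2$. By \eqref{2.5} with $\ell=1/\mu$,
$$
\|\1_{B_0}\nabla R\Pi_\mu\|\le C\Y\mu^{1+d/2}\|e^{\A/\mu^2}R\Pi_\mu\|\le C\Y\mu^{d/2-1}.
$$
On the remaining part of the spectrum above $4\tau^2$, the operator $\nabla R$ is bounded by a
constant. Summing over $\mu$, we get
$\|\1_{B_0}\nabla R(I-\Pi)\|^2\prec1+\tau^{d-2}\le\theta$.

Let $G=R\Pi$ and $w=w_{1/\tau}$. Since $G=e^{-\A/\tau^2}Ge^{\A\Pi/\tau^2}$, estimate \eqref{2.5} gives
$$
\|\1_{B_0}\nabla G\|\le C\Y\tau^{1+d/2}\|wG\|.
$$
We have $|\nabla w|\le d\tau w$ and $w(x)\le(1+\tau|y|)^dw(x-y)$. Hence
$$
\|w\nabla u\|\le C(\tau\|wu\|+\tau^{-1}\|w\A u\|),\qquad\|w(I-S)u\|\le C(M_1\tau)^{-1}\|w\nabla u\|,
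$$
where $C$ does not depend on $M_1$. As $\A G=G\A\Pi$ and $\|\A\Pi\|\le4\tau^2$, it follows that
$\|w(I-S)G\|\le CM_1^{-1}\|wG\|$. Take $M_1=2C$. Bounding the operator norm by the
Hilbert--Schmidt norm, we obtain
$$
\|wG\|^2\le4\|wSR\|^2\le4\int w(x)^2\|Rf_x\|^2\,dx.
$$
By \eqref{3.2} and the Minkowski inequality, the right-hand side is
$\prec\tau^{-d}\cdot\tau^{d-2}/\eta$. So $\|\1_{B_0}\nabla G\|^2\prec\tau^d/\eta$.
\end{proof}

\subsection*{3.2. Fluctuations of the resolvent.}
In the next two lemmas we consider a family of points \eqref{2.1} for which
\begin{equation}\label{3.3}
\Theta(z)\prec\vartheta,\qquad1\le\vartheta\le2\tau^{\gamma-2}.
\end{equation}
Here $\gamma>0$ is fixed and $\vartheta=\vartheta(z)$ is deterministic.

\begin{lemma}
Assume \eqref{3.3}. For all $\kappa'>0$, $p\ge2$, $N$, and all deterministic $f\in L_2(\R^d)$,
\begin{equation}\label{3.4}
[Rf-\E Rf]_p\le C\tau^{-\kappa'}\vartheta^{1/2}[\nabla Rf]_p+C\tau^N\|f\|.
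\end{equation}
\end{lemma}

\begin{proof}
The matrix $g^{(y)}-g$ is supported in $B_y$, and
\begin{equation}\label{3.5}
R-R^{(y)}=R^{(y)}\nabla^*(g^{(y)}-g)\nabla R=R\nabla^*(g^{(y)}-g)\nabla R^{(y)}.
\end{equation}
Hence $\|Rf-R^{(y)}f\|^2\le C\Theta_y^{(y)}\|\1_{B_y}\nabla Rf\|^2$. Let $J_y$ be the indicator of the
event $\Theta_y^{(y)}>\tau^{-2\kappa'}\vartheta$. Put $b_y=\sup_\omega\|\1_{B_y}\nabla Rf\|$. Then
$$
\sum_y\|Rf-R^{(y)}f\|^2\le C\tau^{-2\kappa'}\vartheta\|\nabla Rf\|^2+C\sum_yJ_y\Theta_y^{(y)}b_y^2.
$$
By \eqref{2.3} and Young's inequality, $\sum_yb_y^2\le C\tau^{-K}\|f\|^2$ with some $K=K(d)$. By
\eqref{2.2} and \eqref{3.3}, the number $[J_y\Theta_y^{(y)}]_{p/2}$ is smaller than any power of $\tau$.
It remains to use the Minkowski inequality and Proposition 2.3($1^\circ$).
\end{proof}

\subsection*{3.3. The mean of the resolvent.}

\begin{lemma}
Assume \eqref{3.3}. Then \eqref{3.1} holds with $\vartheta$ in place of $\theta$, and \eqref{3.2} holds.
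\end{lemma}

\begin{proof}
Write \eqref{3.4} with $p=2$ in the direct integral. Since $\widehat f$ is arbitrary and all the
functions involved are continuous in $\xi$, for $|\xi|\le1$ we get
$$
|m|^2\|\phi-\E\phi\|_\Hs^2\le C\tau^{-2\kappa'}\vartheta|m|^2\|\nabla_\xi\phi\|_\Hs^2+C\tau^{2N}.
$$
By \eqref{1.5}, $|m|^{-1}\le C\tau^{-d}$. The function $\E\phi$ is periodic with mean value $1$, and
its Fourier series shows that $\|\E\phi-1\|_\Hs\le\|\nabla_\xi\E\phi\|_\Hs\le\|\nabla_\xi\phi\|_\Hs$. Hence
$$
\|\phi_\perp\|_\Hs^2\le C\tau^{-2\kappa'}\vartheta q+C\tau^2.
$$
Substitute this into \eqref{1.6}. If $2\kappa'<\gamma$ and $\tau$ is small, the term with $q$ is
absorbed. This proves the first assertion.

Now let $|\xi|\le M_1\tau$. Then $\|\phi_\perp\|_\Hs\le\tau^{\gamma/3}$ for small $\tau$. Fix a unit
vector $e$ and put $h(r)=\Re\sigma(re,z)$. By \eqref{1.7},
$$
|rh'(r)-2h(r)|\le\tau^2/2,\quad0<r\le M_1\tau.
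$$
So $h'\ge\tau/2M_1$ wherever $h\ge\tau^2/2$. Consequently, the set $\{h\ge\tau^2/2\}$ is an interval
(possibly empty), and $h$ can be taken as a variable on it. By \eqref{1.5},
$|m|^{-2}\ge(h-\tau^2)^2+\eta^2$. Therefore
$$
\int_0^{M_1\tau}|m(re,z)|^2\,dr\le\frac{4M_1}{\tau^3}+\frac{2M_1}\tau\int_\R\frac{dh}{(h-\tau^2)^2+\eta^2}\le\frac C{\tau\eta}.
$$
Integrating over $e$ and using \eqref{1.3}, we find
$$
[Rf_x]_2^2\le C\int_{|\xi|\le M_1\tau}|m|^2\|\phi\|_\Hs^2\,d\xi\le C\tau^{d-2}/\eta.
$$
Finally, \eqref{3.4} with $\kappa'=\gamma/4$ and the last estimate in \eqref{2.2} give
$$
[Rf_x]_p\le[Rf_x]_2+C\tau^{\gamma/4}\bigl([Rf_x]_p+\tau^{-2}\|f_x\|\bigr)+C\|f_x\|.
$$
For small $\tau$ we absorb $[Rf_x]_p$. As $\tau^{-4}\|f_x\|^2\le C\tau^{d-2}/\eta$, this proves
\eqref{3.2}.
\end{proof}

\subsection*{3.4. Proof of Theorem 3.1.}
We show by induction on $j$ that $\Theta\prec\theta$ for
$\eta\ge\max\{\tau^{2+j\kappa/4};\tau^{d+2-\kappa}\}$. Only finitely many steps are needed.

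For $j=0$ we have $\eta=\tau^2$. Then \eqref{3.2} follows from $\|R\|\le\eta^{-1}$, and Lemma 3.2
applies. Let the assertion hold for $j$, and let $\eta$ be in the range for $j+1$. The number
$\eta_1=\min\{\tau^{-\kappa/4}\eta;\tau^2\}$ is in the range for $j$. By the spectral theorem,
$$
\Theta(z)\le(\eta_1/\eta)^2\,\Theta(\tau^2+i\eta_1)\prec\vartheta:=\tau^{-\kappa/2}\theta(z).
$$
Since $\tau^2\vartheta\le2\tau^{\kappa/2}$, condition \eqref{3.3} holds with $\gamma=\kappa/2$. Lemma 3.4
gives \eqref{3.2}, and Lemma 3.2 gives $\Theta(z)\prec\theta(z)$. This completes the induction. One
more application of Lemma 3.4, with $\vartheta=\theta$, yields \eqref{3.1}. \qed

\para{4}{The effective operator}

In this section $\kappa\in(0,1)$ is arbitrary. We rename it freely when small losses accumulate.

\subsection*{4.1. The measure $\nu_\xi$.}

\begin{lemma}
Let $0<\mu\le1$ and $|\xi|\le1$. For any interval $I\subset[0,\mu^2]$ with $|I|\ge\mu^{d+2}$,
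\begin{equation}\label{4.1}
\nu_\xi(I)\le C\mu^{d-\kappa}(|\xi|^2+\mu^2)|I|.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{1.4} and \eqref{3.1} with $\eta=\tau^{d+2-\kappa/2}$. Then $\theta\le2\tau^d/\eta$, and
$$
\nu_\xi([\tau^2-\eta,\tau^2+\eta])\le2\eta^2\|\phi_\perp\|_\Hs^2\le C\tau^{2d+2-\kappa}(|\xi|^2+\tau^2).
$$
For $\mu_j=2^{-j}\mu$, the set $I\cap[\mu_j^2/4,\mu_j^2]$ is covered by at most
$C(1+|I|\mu_j^{-d-2})$ such intervals with $\mu_j/2\le\tau\le\mu_j$. Summation over $j\ge0$ gives
\eqref{4.1}.
\end{proof}

\subsection*{4.2. Expansion of $\sigma(\xi,z)$.}
We assign the weight $|\beta|+2j$ to the monomial $\xi^\beta z^j$.

\begin{theorem}
There is a real polynomial $\Ss(\xi,z)$ with monomials of weight at most $d+1$ that has the following
properties. It is even in $\xi$, it vanishes for $\xi=0$, and its part of weight two is
$g^0\xi\cdot\xi$. For every $M\ge1$, for small $\tau$, for $z$ as in \eqref{2.1}, and for
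$|\xi|\le M\tau$,
\begin{equation}\label{4.2}
|\sigma(\xi,z)-\Ss(\xi,z)|\le C\tau^{d+2-\kappa}.
\end{equation}
\end{theorem}

\begin{proof}
Put $k=d+1$, and let $\sigma^{(k)}=\partial_z^k\sigma$. We first estimate this derivative at a negative
point $-s$, where $0<s\le1$. By \eqref{1.4}, \eqref{4.1}, and dyadic summation,
\begin{equation}\label{4.3}
|\sigma^{(k)}(\xi,-s)|=k!\int\frac{d\nu_\xi(\lambda)}{(\lambda+s)^{k+1}}\le Cs^{(d-\kappa)/2+1-k},\quad|\xi|\le s^{1/2}.
\end{equation}
Here we used that $2k\ge d+2$.

The form $(g\nabla_\xi u,\nabla_{\overline\xi}v)_\Hs-z(u,v)_\Hs$ is holomorphic in $(\xi,z)$. For complex
$|\xi|\le2c_1s^{1/2}$ and $|z+s|\le s/2$, with a small constant $c_1$, its real part at $v=u$ is at
least $c(\|\nabla u\|_\Hs^2+s\|u\|_\Hs^2)$. By the Lax--Milgram lemma in $\Hs^1\cap\Hs_\perp$, the function
$\sigma$ extends holomorphically to this set, and $|\sigma|\le Cs$ there. So the function
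$$
F(\zeta)=s^{k-1}\sigma^{(k)}(s^{1/2}\zeta,-s)
$$
is bounded in every $C^N$ on the real ball $|\zeta|\le c_1$, uniformly in $s$. By \eqref{4.3},
$|F|\le Cs^{(d-\kappa)/2}$. We use the interpolation inequality
$\|F\|_{C^n}\le C\|F\|_{C^0}^{1-n/N}\|F\|_{C^N}^{n/N}$ with a large $N$. After renaming $\kappa$, it gives
\begin{equation}\label{4.4}
|\partial_\xi^\beta\sigma^{(k)}(\xi,-s)|\le C_\beta s^{(d-\kappa-|\beta|)/2+1-k},\quad|\xi|\le c_1s^{1/2}.
\end{equation}

Let $T_s(\xi,z)$ be the Taylor polynomial of degree $k-1$ of $\sigma(\xi,\cdot)$ at the point $-s$. Put
$s_0=(M\tau/c_1)^2$. By \eqref{1.4},
$$
\sigma(\xi,z)-T_{s_0}(\xi,z)=-\int\Bigl(\frac{z+s_0}{\lambda+s_0}\Bigr)^k\frac{d\nu_\xi(\lambda)}{\lambda-z}.
$$
We cut $[0,4\tau^2]$ into intervals of length comparable to $\tau^{d+2}\le\eta$. By \eqref{4.1}, this
part of the integral is $O(\tau^{d+2-\kappa}|\ln\tau|)$. A dyadic interval $[\mu^2/4,\mu^2]$ with
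$4\tau\le\mu\le1$ contributes $O(\tau^{2k}\mu^{d+2-\kappa-2k})$. The rest contributes $O(\tau^{2k})$, by
\eqref{1.4}. Hence $|\sigma-T_{s_0}|\le C\tau^{d+2-\kappa}$, after renaming $\kappa$.

Differentiating $T_s$ in $s$, we obtain
$$
T_{s_0}=T_1+\int_{s_0}^1W_s\,ds,\qquad W_s(\xi,z)=\frac{(z+s)^{k-1}}{(k-1)!}\,\sigma^{(k)}(\xi,-s).
$$
Let $\mathcal JW$ be the sum of the terms of weight at most $d+1$ in the Taylor series of $W$ at
$(0,0)$. By \eqref{4.4}, the coefficients of weight $n$ of $W_s$ are $O(s^{(d-\kappa-n)/2})$, and
$$
|W_s-\mathcal JW_s|\le Cs^{(d-\kappa)/2}(\tau s^{-1/2})^{d+2},\quad s\ge s_0.
$$
For $n\le d+1$ the function $s^{(d-\kappa-n)/2}$ is integrable at zero. So we can define
$$
\Ss=\mathcal JT_1+\int_0^1\mathcal JW_s\,ds.
$$
Then
$$
T_{s_0}-\Ss=(T_1-\mathcal JT_1)+\int_{s_0}^1(W_s-\mathcal JW_s)\,ds-\int_0^{s_0}\mathcal JW_s\,ds,
$$
and each of the three terms is $O(\tau^{d+2-\kappa})$. This proves \eqref{4.2}.

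The polynomial $\Ss$ is real, is even in $\xi$, and vanishes for $\xi=0$, because $\sigma(\xi,-s)$ has
these properties. So its part of weight two is a quadratic form $\Ss_2(\xi)$, and there are no terms
of lower weight. Let $z_0=1+i$, and let $\widehat f$ have compact support. By \eqref{1.3} and
\eqref{4.2}, as $\eps\to0$,
$$
\E((\A_\eps-z_0)^{-1}f,f)=\int|\widehat f(\xi)|^2\eps^2m(\eps\xi,\eps^2z_0)\,d\xi\to\int\frac{|\widehat f(\xi)|^2}{\Ss_2(\xi)-z_0}\,d\xi.
$$
The left-hand side also tends to $((\A^0-z_0)^{-1}f,f)$. Therefore $\Ss_2(\xi)=g^0\xi\cdot\xi$.
\end{proof}

\subsection*{4.3. The effective operator.}
We have $\partial_z\Ss=O(|\xi|^2)$. Hence, near $\xi=0$, the equation $\lambda=\Ss(\xi,\lambda)$ has an even
analytic solution $\lambda(\xi)=g^0\xi\cdot\xi+O(|\xi|^4)$. Let $P(\xi)$ be its Taylor polynomial of degree
$d+1$. If $d\le2$, then $P(\xi)=g^0\xi\cdot\xi$. If $d\ge3$, we add to $P$ a term $K|\xi|^{2d}$, where $K$
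depends on the initial data and is so large that $P(\xi)\ge\alpha|\xi|^2/2$ on $\R^d$. The
\textit{effective operator} is
\begin{equation}\label{4.5}
\Ae=\eps^{-2}P(\eps D).
\end{equation}
Since $\Ss(\xi,P(\xi))=P(\xi)+O(|\xi|^{d+2})$, under the assumptions of \eqref{4.2} we have
\begin{equation}\label{4.6}
\bigl|m(\xi,z)^{-1}-(P(\xi)-z)\bigr|\le C\bigl(\tau^2|P(\xi)-z|+\tau^{d+2-\kappa}\bigr).
\end{equation}

The next theorem is a substitute for the Floquet--Bloch theory. It says that $P$ plays the part of
the first band function, and that the band has width at most $|\xi|^{d+2-\kappa}$ in $\lambda$.

\begin{theorem}
There is $\xi_0\in(0,1]$ such that, for $0<|\xi|\le\xi_0$ and $0<\eta\le P(\xi)$,
\begin{equation}\label{4.7}
\int\frac{(\lambda-P(\xi))^2}{(\lambda-P(\xi))^2+\eta^2}\,d\rho_\xi(\lambda)\le C\Bigl(|\xi|^2+\frac{|\xi|^{d+2-\kappa}}\eta\Bigr).
\end{equation}
The constant $C$ depends only on the initial data and $\kappa$.
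\end{theorem}

\begin{proof}
Put $\tau^2=P(\xi)$; then $\tau$ is comparable to $|\xi|$. If $\eta<\tau^{d+2}$, the estimate is trivial.
Otherwise let $z=\tau^2+i\eta$. By \eqref{1.3}, the left-hand side equals
$\Re(1+i\eta m)=\Re\bigl(m(m^{-1}+i\eta)\bigr)$. It remains to use \eqref{4.6} and $|m|\le\eta^{-1}$.
\end{proof}

\section*{Chapter 2. Operator error estimates}

\para{5}{Approximation of the operator exponentials}

\subsection*{5.1. The main theorem.}

\begin{theorem}
Suppose that Condition \textnormal{1.1} is satisfied, and let $\Ae$ be the operator \eqref{4.5}. Then
estimates \eqref{0.2} and \eqref{0.3} hold for all $\kappa>0$ and $0<\eps\le1$. The constant $C$ depends
only on the initial data and $\kappa$.
\end{theorem}

\begin{proof}
We may assume that $\kappa<1$. All the exponentials are contractions. So the part of $f$ with
frequencies $|\xi|>\xi_0/\eps$ gives an error at most $C\eps\|f\|_{H^1}$. To the other part we apply the
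dilation and formula \eqref{1.1}. Put $k=\eps\xi$, so that $|k|\le\xi_0$. We have to estimate
$$
I(k)=\int|F(\lambda)-F(P(k))|^2\,d\rho_k(\lambda),
$$
where $F(\lambda)=e^{-it\lambda^{1/2}/\eps}$ for \eqref{0.2} and $F(\lambda)=e^{-\lambda t/\eps^2}$ for
\eqref{0.3}. In these two cases define $\eta\le P(k)$ by
$$
\frac1\eta=\frac1{P(k)}+\frac{|t|}{\eps P(k)^{1/2}}\qquad\text{and}\qquad\frac1\eta=\frac1{P(k)}+\frac{|t|}{\eps^2},
$$
respectively. Then $|F(\lambda)-F(P(k))|\le\min\{2;|\lambda-P(k)|/\eta\}$ for $\lambda\ge0$. So $I(k)$ is at
most $8$ times the left-hand side of \eqref{4.7}. Hence
$$
I(\eps\xi)\le C\bigl(\eps^2|\xi|^2+\eps^{d-\kappa}|\xi|^{d-\kappa}+\eps^{d-\kappa}|t|\,|\xi|^{n-\kappa}\bigr),
$$
where $n=d+1$ in the first case and $n=d+2$ in the second. We multiply by $|\widehat f(\xi)|^2$ and
integrate.
\end{proof}

\subsection*{5.2. Homogenization of solutions of the wave equation.}
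Let $u_\eps$ be the solution of the problem
$$
\partial_t^2u_\eps=\div g(x/\eps)\nabla u_\eps,\quad u_\eps(\cdot,0)=f,\quad\partial_tu_\eps(\cdot,0)=0.
$$
Let $u_\eps^{\mathrm{eff}}$ and $u_0$ be the solutions of the same problem for $\Ae$ and $\A^0$.

\begin{corollary}
For $t\in\R$, $\kappa>0$, $0<\eps\le1$, and $s=\max\{3;(d+1)/2\}$ we have
\begin{align*}
[u_\eps(\cdot,t)-u_\eps^{\mathrm{eff}}(\cdot,t)]_2&\le C\bigl(\eps+\eps^{d/2-\kappa}(1+|t|)^{1/2}\bigr)\|f\|_{H^{(d+1)/2}},\\
[u_\eps(\cdot,t)-u_0(\cdot,t)]_2&\le C\bigl(\eps+\eps^{d/2-\kappa}(1+|t|)^{1/2}+\eps^2|t|\bigr)\|f\|_{H^s}.
\end{align*}
\end{corollary}

The first estimate follows from \eqref{0.2} for $t$ and $-t$. For the second, use in addition that
$|P(k)^{1/2}-(g^0k\cdot k)^{1/2}|\le C|k|^3$ for $|k|\le1$.

\para{6}{Estimates for individual realizations}

\subsection*{6.1. Approximation of the resolvent in the operator norm.}
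Let $R_0=(P(D)-z)^{-1}$.

\begin{theorem}
Let $0<\kappa<1$, $N\ge1$, and $\mathcal B=B(0,\tau^{-N})$. For $\tau^{d+2-\kappa}\le\eta\le\tau^2$ we have
\begin{equation}\label{6.1}
\|\1_{\mathcal B}(R-R_0)\1_{\mathcal B}\|\prec\frac1\eta\Bigl(\tau+\Bigl(\frac{\tau^{d+2}}\eta\Bigr)^{1/2}+\frac\eta{\tau^2}\Bigr).
\end{equation}
\end{theorem}

The expression in brackets is a positive power of $\tau$ if also $\eta\le\tau^{2+\kappa}$, while
$\|R_0\|=\eta^{-1}$.

\begin{proof}
It suffices to obtain the bound $\tau\theta^{1/2}/\eta+\tau^{-2}$. Note that $\tau^2\theta\le2\tau^\kappa$.

First we estimate $\|\E R-R_0\|\le\|R-R_0\|_{L_2\to\mathfrak H}$. Fix a large $M$ and split the frequencies
into three zones. For $|\xi|\le M\tau$, relations \eqref{4.6} and \eqref{3.1} give
$$
\|m\phi-(P(\xi)-z)^{-1}\|_\Hs\prec\tau^2\theta/\eta+\tau\theta^{1/2}/\eta\le C\tau\theta^{1/2}/\eta.
$$
For $M\tau\le|\xi|\le1$, Lemma 1.2 and \eqref{3.1} show that
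$\Re\sigma=q-\tau^2\|\phi_\perp\|_\Hs^2\ge\alpha|\xi|^2/2$. Hence $|m|\le C|\xi|^{-2}$ and
$\|m\phi\|_\Hs\prec\tau^{-2}$. For $|\xi|\ge1$ we use $\|R\1_{\{|D|\ge1\}}\|\le\|\nabla R^*\|\le C\tau/\eta$. In the
last two zones the symbol of $R_0$ is $O(\tau^{-2})$.

Now we estimate $R-\E R$. Let $\mathcal B'$ be the union of the cells $Q_x$ that meet $\mathcal B$. Let
$\mathsf P$ be the orthogonal projection onto the functions that are constant on each of these cells
and vanish outside $\mathcal B'$. Its rank $n$ is $O(\tau^{-Nd})$. By the Poincar\'e inequality and
\eqref{2.2},
$$
\|\1_{\mathcal B'}R\1_{\mathcal B'}-\mathsf PR\mathsf P\|\le C\tau/\eta.
$$
So it is enough to consider the matrix $X=\mathsf PR\mathsf P$. The two formulas \eqref{3.5} imply that
\begin{align*}
\Delta_y^*\Delta_y&\le C\Theta_y^{(y)}(\nabla R\mathsf P)^*\1_{B_y}\nabla R\mathsf P,\\
\Delta_y\Delta_y^*&\le C\Theta_y^{(y)}(\nabla R^*\mathsf P)^*\1_{B_y}\nabla R^*\mathsf P.
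\end{align*}
By \eqref{2.3}, the sum over $|y|>\tau^{-N-d-3}$ is smaller than any power of $\tau$. The sum over the
other $y$ has norm at most $C\max_y\Theta_y^{(y)}\cdot\tau^2/\eta^2\prec\theta\tau^2/\eta^2$, by Theorem 3.1.
Apply Proposition 2.3($2^\circ$) with $p$ so large that $n^{1/2p}$ is an arbitrarily small negative
power of $\tau$. We get $\|X-\E X\|\prec\tau\theta^{1/2}/\eta$.
\end{proof}

\subsection*{6.2. Eigenfunctions with small eigenvalues.}

\begin{theorem}
Let $0<\kappa<1/2$ and $N\ge1$. Almost surely there is $\lambda_0>0$ with the following property. If
$\psi\in L_2(\R^d)$, $\A\psi=\lambda\psi$, $0<\lambda\le\lambda_0$, and $|x|\le\lambda^{-N}$, then
$$
\|\psi\|_{L_2(B(x,L))}\le\lambda^{\kappa/5}\|\psi\|,\qquad L=\lambda^{-(d+1)/2+\kappa}.
$$
\end{theorem}

\begin{proof}
Consider a sequence $\tau_j\to0$ with $\tau_{j+1}^2=\tau_j^2-\tau_j^{d+2}$. It decreases like a power of $j$.
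Apply Theorem 6.1 with $\tau=\tau_j$, $\eta=\tau^{d+2-\kappa}$, and $\mathcal B=B(0,\tau^{-2N-d-3})$. By the
Borel--Cantelli lemma, almost surely
$$
\eta\|\1_{\mathcal B}(R-R_0)\1_{\mathcal B}\|\le\tau^{9\kappa/20}\quad\text{for all large }j.
$$
Given a small $\lambda$, choose $\tau=\tau_j$ with $|\lambda-\tau^2|\le\eta$. Then $\psi=(\lambda-z)R\psi$ and
$|\lambda-z|\le2\eta$. Put $E=B(x,L)$. By \eqref{2.3}, the norm $\|\1_ER(I-\1_{\mathcal B})\|$ is smaller than
any power of $\tau$. Therefore
\begin{equation}\label{6.2}
\|\1_E\psi\|\le\bigl(2\eta\|\1_ER_0\|+C\tau^{9\kappa/20}\bigr)\|\psi\|.
\end{equation}

Let $f$ be supported in $E$. We estimate $\|R_0^*f\|^2=\int|\widehat f|^2|P-z|^{-2}\,d\xi$. Outside the shell
$|P-\tau^2|\le\tau^2/2$ the integral is at most $C\tau^{-4}\|f\|^2$. The shell lies in a ball
$|\xi|\le C\tau$ in which $P$ is convex, and it is covered by the $2d$ sets $\{\pm\partial_lP\ge c\tau\}$. Inside
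this ball, each such set meets every line parallel to the axis $\xi_l$ in an interval. On that interval
$\int|P-z|^{-2}\,d\xi_l\le C/(\tau\eta)$. If $\xi'$ denotes the other coordinates, then
$\int\sup_{\xi_l}|\widehat f|^2\,d\xi'\le CL\|f\|^2$, by the Cauchy inequality and the Plancherel theorem.
Hence
$$
\eta^2\|\1_ER_0\|^2\le C(\eta^2\tau^{-4}+L\eta/\tau)\le C\tau^\kappa.
$$
Substitute this into \eqref{6.2}. Since $\lambda^{\kappa/5}$ is comparable to $\tau^{8\kappa/20}$, the theorem
follows.
\end{proof}

\para{7}{Sharpness of the estimates}

\subsection*{7.1. Statement.}
We consider the two-phase checkerboard. Each $\omega_y$ takes the values $+$ and $-$ with positive
probabilities, and $g=g_{\omega_y}I$ on $Q_y$, where $0<g_-<g_+$ are numbers. In this section constants
may also depend on $g_\pm$ and on the two probabilities.

\begin{theorem}
For the two-phase checkerboard, let $\kappa>0$ and $s\ge0$. If $\eps$ is sufficiently small and
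$\eps^{-\kappa}\le T\le\eps^{-d}$, then \eqref{0.4} holds for any deterministic operators $K(t)$.
\end{theorem}

In the proof we assume that $0<\kappa<1/2$, that $\tau$ is small, and that
\begin{equation}\label{7.1}
\tau^{d+2-\kappa}\le\eta\le\tau^{2+\kappa}.
\end{equation}
Let $\Xi=\{\xi:|P(\xi)-\tau^2|\le\eta\}$. For $\xi\in\Xi$ the number $|\xi|$ is comparable to $\tau$. By
\eqref{4.6} (with $\kappa/2$ in place of $\kappa$), \eqref{1.6}, and \eqref{3.1},
\begin{equation}\label{7.2}
|m|^{-1}\le3\eta,\quad\|\phi_\perp\|_\Hs\le\tau^{\kappa/3},\quad c\tau\le\|\nabla_\xi\phi\|_\Hs\le C\tau.
\end{equation}
The same holds for $\overline z$. We put
$$
\Phi_\xi=e^{i\xi\cdot x}\phi(\xi,z),\qquad\widetilde\Phi_\xi=e^{i\xi\cdot x}\phi(\xi,\overline z).
$$
By \eqref{2.3}, the resolvent extends to bounded functions, and \eqref{1.3} means that
$m\Phi_\xi=Re^{i\xi\cdot x}$ and $\overline m\widetilde\Phi_\xi=R^*e^{i\xi\cdot x}$. In particular,
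$\|\nabla\Phi_\xi\|_{L_2(Q)}$ and $\|\nabla\widetilde\Phi_\xi\|_{L_2(Q)}$ are bounded by a fixed negative power
of $\tau$, for every $\omega$.

The superscript $\pm$ means that $\omega_0$ is set equal to $\pm$. Both values have positive probability, so
$[X^\pm]_p\le C[X]_p$ for any $X$.

\subsection*{7.2. Scattering by one cell.}

\begin{lemma}
Let $\xi,\xi'\in\Xi$ and $|\xi-\xi'|\le\tau^{1+\kappa}$. Then
$$
\Gamma(\xi,\xi'):=\E\int_Q\nabla\Phi_\xi^-\cdot\overline{\nabla\widetilde\Phi_{\xi'}^+}\,dx\quad\text{satisfies}\quad|\Gamma(\xi,\xi')|\ge c\tau^2.
$$
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_\xi$ and $\|\cdot\|_Q=\|\cdot\|_{L_2(Q)}$, and put $\ell=\tau^{-1+\kappa/6}$. Define
$\psi\in H_0^1(B(0,\ell))$ by
$$
\int g^+\nabla\psi\cdot\overline{\nabla v}\,dx=-(g_+-g_-)\int_Q\nabla\Phi^-\cdot\overline{\nabla v}\,dx,\quad v\in H_0^1(B(0,\ell)).
$$
Then $\div g^+\nabla(\Phi^-+\psi)=\div g^-\nabla\Phi^-$ in $B(0,\ell)$. Taking $v=\psi$, we find
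\begin{equation}\label{7.3}
\|\nabla\psi\|_Q\le(1-g_-/g_+)\|\nabla\Phi^-\|_Q,\qquad\|\nabla\psi\|_{L_2(B(0,\ell))}\le C\|\nabla\Phi^-\|_Q.
\end{equation}

Let $\Psi$ be either $\Phi$ or $\widetilde\Phi_{\xi'}$, and put $W=\Phi^-+\psi-\Psi^+$. We claim that
\begin{equation}\label{7.4}
\E\|\nabla W\|_Q^2=o(\tau^2).
\end{equation}
We apply \eqref{2.4} to $W$ in the medium $g^+$. By \eqref{7.2}, \eqref{7.3}, and the Friedrichs inequality,
$$
\ell^{-1-d/2}\bigl[\|W\|_{L_2(B(0,\ell))}\bigr]_2\le C\bigl(\ell^{-1}\tau^{\kappa/3}+|\xi-\xi'|+\ell^{-d/2}\tau\bigr)\le C\tau^{1+\kappa/6}.
$$
Next, $-\div g\nabla\Phi=z\Phi+m^{-1}e^{i\xi\cdot x}$, where $|z|+|m|^{-1}\le C\tau^2$. The local boundedness
estimate of De Giorgi and Moser gives
$$
\|\Phi\|_{L_\infty(B(0,1/\tau))}\le C\bigl(1+\tau^{d/2}\|\Phi\|_{L_2(B(0,2/\tau))}\bigr),
$$
and the same is true for $\Psi$. The right-hand side has a bounded second moment. Hence
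$$
\ell\bigl[\|\div g^+\nabla W\|_{L_\infty(B(0,\ell))}\bigr]_2\le C\ell\tau^2=C\tau^{1+\kappa/6}.
$$
So the event $\Y^+\le\tau^{-\kappa/12}$ contributes $O(\tau^{2+\kappa/6})$ to \eqref{7.4}. The opposite event has
probability smaller than any power of $\tau$, while $\|\nabla W\|_Q$ is bounded by a fixed negative power
of $\tau$. This proves \eqref{7.4}.

Take $\Psi=\Phi$. By \eqref{7.3} and \eqref{7.4},
$\E\|\nabla\Phi^+\|_Q^2\le C\E\|\nabla\Phi^-\|_Q^2+o(\tau^2)$. Since $\E\|\nabla\Phi\|_Q^2$ is comparable to $\tau^2$,
so is $\E\|\nabla\Phi^-\|_Q^2$. Now take $\Psi=\widetilde\Phi_{\xi'}$. Then \eqref{7.4} and \eqref{7.3} give
$$
\Re\Gamma=\Re\E\int_Q\nabla\Phi^-\cdot\overline{\nabla(\Phi^-+\psi)}\,dx+o(\tau^2)\ge\frac{g_-}{g_+}\E\|\nabla\Phi^-\|_Q^2+o(\tau^2).\qedhere
$$
\end{proof}

\subsection*{7.3. Proof of Theorem 7.1.}
Let $\xi\in\Xi$ and $\Phi=\Phi_\xi$. The variables $\E(\Phi\mid\omega_y)-\E\Phi$, $y\in\Z^d$, are mutually
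orthogonal projections of $\Phi-\E\Phi$. We use the Bessel inequality and then shift each $y$ to the
origin by stationarity. This gives
$$
\|\phi-\E\phi\|_\Hs^2\ge c\int_{\R^d}|\E(\Phi^+-\Phi^-)|^2\,dx.
$$
By the resolvent identity, $\Phi^+-\Phi^-=-(g_+-g_-)R^+\nabla^*\1_Q\nabla\Phi^-$. This function decays
exponentially by \eqref{2.3}. Pairing it with $e^{i\xi'\cdot x}$, we see that the Fourier transform of its
expectation at $\xi'\in\Xi$ equals
$$
-(2\pi)^{-d/2}(g_+-g_-)\,m(\xi',z)\,\Gamma(\xi,\xi').
$$
By \eqref{7.1}, the set $\{\xi'\in\Xi:|\xi'-\xi|\le\tau^{1+\kappa}\}$ has measure at least
$c\tau^{(1+\kappa)(d-1)}\eta/\tau$. So the Plancherel theorem, \eqref{7.2}, and Lemma 7.2 yield
$$
\|\phi-\E\phi\|_\Hs^2\ge c\,\tau^{d+2+d\kappa}/\eta.
$$
Fix $f$ with $\|f\|=1$ and $\operatorname{supp}\widehat f\subset\Xi$. By \eqref{1.3} and \eqref{7.2},
\begin{equation}\label{7.5}
\eta\,[Rf-\E Rf]_2\ge c\,(\tau^{d+2+d\kappa}/\eta)^{1/2}.
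\end{equation}

Let $\zeta=z^{1/2}$ with $\Im\zeta>0$. Then $|\zeta|$ is comparable to $\tau$, $\Im\zeta$ is comparable to
$\eta/\tau$, and
$$
R=\frac i\zeta\int_0^\infty e^{i\zeta t}\cos(t\A^{1/2})\,dt.
$$
Put $V(t)=[\cos(t\A^{1/2})f-\E\cos(t\A^{1/2})f]_2\le1$. For any $T_1>0$ we obtain
\begin{equation}\label{7.6}
\eta\,[Rf-\E Rf]_2\le C\sup_{0\le t\le T_1}V(t)+Ce^{-cT_1\eta/\tau}.
\end{equation}
Let $\eps^{-2\kappa}\le T\le\eps^{-d}$. We choose $\tau=\eps$, $\eta=\eps^{2-\kappa}/T$, and $T_1=T/\eps$. Then
\eqref{7.1} holds and $T_1\eta/\tau=\eps^{-\kappa}$. By \eqref{7.5} and \eqref{7.6},
$$
\sup_{0\le t\le T/\eps}V(t)\ge c\,\eps^{d/2+(d+1)\kappa/2}T^{1/2}.
$$
After the dilation, $f$ becomes a function whose Fourier transform is supported in a fixed ball. So its
norm in $H^s$ is bounded, and the time interval becomes $[0,T]$. Finally, the expectation is the best
deterministic approximation in $\mathfrak H$. Replacing $\kappa$ by $\kappa/(d+2)$, we arrive at \eqref{0.4} for
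small $\eps$. It suffices to consider small $\kappa$, since the assertion becomes weaker as $\kappa$ grows. \qed

\end{document}
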